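\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\sm}{\mathfrak{m}}
\newcommand{\osc}{\mathsf{D}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[The optimal class for higher order trace formulas]
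{The optimal class of functions for the Koplienko and higher order trace formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq2$, let $A$ be a selfadjoint operator and let $K$ be a selfadjoint operator in the Schatten class $\Sc^n$. We prove that the trace formula of order $n$ holds for every function $f$ with Lipschitz derivative $f^{(n-1)}$ and every pair $(A,K)$ for which the operator Taylor remainder is of trace class. We then determine the functions for which this happens for all pairs. The criterion is an explicit oscillation condition on the scalar Taylor remainders of $f$. It shows, for instance, that the sharp modulus of continuity for $f^{(n)}$ is $1/\log\log(1/r)$. These results remove the factorization hypothesis from the Koplienko trace formula of \cite{CLSS} and identify the optimal class of functions at every order $n\geq 2$.
\end{abstract}

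\maketitle

\section{Introduction}

Let $\Hc$ be a separable infinite dimensional Hilbert space, and write $\Sc^p$ for its Schatten classes, with norms $\|\cdot\|_p$. Fix an integer $n\geq2$. Given a possibly unbounded selfadjoint operator $A$ and $K=K^*\in\Sc^n$, we study the Taylor remainder
\begin{equation}\label{rem}
R_n(f;A,K)=f(A+K)-\sum_{k=0}^{n-1}\frac1{k!}\,\frac{d^k}{dt^k}f(A+tK)_{|t=0}.
\end{equation}
Koplienko \cite{Ko} for $n=2$, and Potapov, Skripka and Sukochev \cite[Theorem 1.1]{PSS} for every $n$, found a function $\eta_n\in L^1(\R)$, depending only on $A$ and $K$, such that
\begin{equation}\label{TF}
\tr R_n(f;A,K)=\int_\R f^{(n)}(t)\,\eta_n(t)\,dt
\end{equation}
for a class of functions containing $C_c^\infty(\R)$. The right-hand side makes sense on the much larger space
\[
W^n=\{f\in C^{n-1}(\R): f^{(n-1)}\text{ is Lipschitz}\}.
\]
So does the remainder, as an element of $\Sc^{3/2}$; see Definition \ref{defR}. This paper decides for which $f\in W^n$ the formula \eqref{TF} is true.

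At order one, Peller \cite{Pe16} showed that the maximal class for the Lifshits--Krein formula consists of the operator Lipschitz functions. At higher orders, \eqref{TF} was extended to the Besov class $B^n_{\infty1}(\R)$ in \cite{Pe05} for $n=2$ and in \cite{AP11} for all $n$. It fails on $C^n$, because the remainder need not be of trace class \cite{CLPST,PSST}. Coine, Le Merdy, Skripka and Sukochev \cite{CLSS} proved higher order $\Sc^2$-differentiability of operator functions, later extended to $\Sc^p$ in \cite{LS,Co}. From this they deduced \cite[Theorem 5.1]{CLSS} the case $n=2$ of \eqref{TF} for $f\in C^2(\R)$ with bounded $f''$ whose second divided difference factors as
\begin{equation}\label{facto}
f^{[2]}(s,t,u)=\langle a(s,t),b(t,u)\rangle,
\end{equation}
where $a,b$ are bounded Borel functions with values in a separable Hilbert space. Chattopadhyay, Coine, Giri and Pradhan enlarged this class in \cite{CCGP1}, still under a factorization hypothesis. In \cite{CCGP2} they obtained a class containing $B^n_{\infty1}(\R)$ at every order, and recorded that finding the optimal class is an open problem for $n\geq2$.

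Our first main result (Theorem \ref{ThmA}) concerns a single pair $(A,K)$ and makes no further assumption on the function:
\[
\text{if $f\in W^n$ and $R_n(f;A,K)\in\Sc^1$, then \eqref{TF} holds.}
\]
In fact \eqref{TF} holds for every $f\in W^n$ once the trace is computed along a suitable sequence of finite rank projections.

Our second main result (Theorem \ref{ThmB}) describes the functions whose remainders are always of trace class. It involves only the scalar remainders
\[
T_tf(h)=\frac1{h^n}\Big(f(t+h)-\sum_{k=0}^{n-1}\frac{f^{(k)}(t)}{k!}h^k\Big),\qquad h\in\R^*=\R\setminus\{0\}.
\]
Put $\ell(h)=\lfloor\log_2|h|\rfloor$ and order $\R^*$ one dyadic annulus after another:
\[
h\preceq h'\quad\text{if}\quad \ell(h)<\ell(h'),\quad\text{or if}\quad\ell(h)=\ell(h')\text{ and }h\leq h'.
\]
For a finite sequence $c=(c_1,\dots,c_{2^L})$ let
\begin{equation}\label{defD}
\osc(c)=\sum_I\frac{|I|}{2^L}\Big(\frac1{|I|}\sum_{i\in I}|c_i-c_I|^2\Big)^{1/2},
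\end{equation}
where $I$ runs over the dyadic blocks of $\{1,\dots,2^L\}$ and $c_I$ is the mean of $c$ on $I$. We prove that $R_n(f;A,K)\in\Sc^1$ for all $A$ and $K$ if and only if
\begin{equation}\label{crit}
[f]_n:=\sup\,\osc\big(T_tf(h_1),\dots,T_tf(h_{2^L})\big)<\infty,
\end{equation}
the supremum being taken over $t\in\R$, $L\geq0$ and $h_1\preceq\dots\preceq h_{2^L}$. The restriction to $W^n$ is natural, since the estimate $\|R_n(f;A,K)\|_1\le C\|K\|_n^n$ for scalars already forces $f^{(n-1)}$ to be Lipschitz. As an application, Proposition \ref{modulus} shows that the sharp condition on the modulus of continuity of $f^{(n)}$ is $\omega(r)=O(1/\log\log(1/r))$, whereas the Besov class corresponds to the Dini condition. Our methods do not cover the order $n=1$.

The main tool is Theorem \ref{mult}. It states that a multiple operator integral with a symbol of Mikhlin type takes values in $\Sc^1$ if the symbol vanishes on two particular planes. Section \ref{secMOI} formulates it, and Section \ref{secmart} proves it by martingale methods. Section \ref{sectrace} combines it with a finite dimensional approximation to obtain the first main result. In Section \ref{secclass} it reduces the problem of order $n$ to matrices of the form $[c_{\max(i,j)}]$. Operators and Schur multipliers with such kernels were studied in \cite{AJPR}, where the necessary and the sufficient conditions for the trace class are separated by a gap. We estimate the trace norm of these matrices from both sides by \eqref{defD}.

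Throughout, $C$ denotes a constant that may depend on orders, exponents and fixed auxiliary functions, but never on the size of the matrices. The symbol $\asymp$ means equivalence up to such constants. We write $\Sc^\infty$ for the bounded operators, $p'$ for the exponent conjugate to $p$, and $\one=(1,\dots,1)$.

\section{Multiple operator integrals}\label{secMOI}

All the essential estimates concern matrices. Let $A$ be a Hermitian matrix, with an orthonormal basis of eigenvectors indexed by a finite set $\Omega$ and with eigenvalues $(\lambda_e)_{e\in\Omega}$. For $\psi:\R^{N+1}\to\mathbb C$, let $\Gamma^A(\psi)(X_1,\dots,X_N)$ be the matrix whose $(e_0,e_N)$ entry is
\[
\sum_{e_1,\dots,e_{N-1}}\psi(\lambda_{e_0},\dots,\lambda_{e_N})\,X_1(e_0,e_1)\cdots X_N(e_{N-1},e_N).
\]
The divided differences of $f\in C^k(\R)$ are given by the Hermite--Genocchi formula
\begin{equation}\label{HG}
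f^{[k]}(y)=\int_{\Theta_k}f^{(k)}(\theta\cdot y)\,d\theta,\qquad y\in\R^{k+1},
\end{equation}
where $\Theta_k$ is the standard simplex, with total mass $1/k!$. If $f\in W^n$, then $f^{[n]}(y)$ is defined by the usual recursion whenever the coordinates of $y$ are not all equal. In particular $T_tf(h)=f^{[n]}(t+h,t,\dots,t)$.

For a function $\phi$ on $E\times E$, the Schur multiplier norm $\|\phi\|_\sm$ is the supremum of $\|[\phi(s,u)v_sw_u]\|_1$ over finitely supported unit vectors $v,w\in\ell^2(E)$. We use its standard properties. It is submultiplicative, it does not increase under substitutions in $s$ and in $u$, and $\|\alpha(s)\beta(u)\|_\sm\leq\|\alpha\|_\infty\|\beta\|_\infty$. If $\phi$ is supported on $\bigcup_kE_k\times F_k$, with the $E_k$ disjoint and the $F_k$ disjoint, then $\|\phi\|_\sm$ is the supremum of the norms of the blocks. Summing over the middle index and using the Cauchy--Schwarz inequality gives, as in \cite{CLPST},
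\begin{equation}\label{slices}
\|\Gamma^A(\Phi)(U,V)\|_1\leq\sup_t\|\Phi(\cdot,t,\cdot)\|_\sm\,\|U\|_2\|V\|_2 .
\end{equation}

We now introduce the symbols of Mikhlin type. Let $\Delta=\R\one$ be the diagonal of $\R^{N+1}$. Let $\Ac$ be the Banach algebra of functions $\int e^{i\xi\cdot x}d\mu(\xi)$ on $\R^{N+1}$, with norm $\int(1+|\xi|)^{1/4}d|\mu|(\xi)$. It contains $C_c^\infty(\R^{N+1})$. Fix $\chi_N\in C_c^\infty(\R^{N+1}\setminus\Delta)$, supported in $[-3,3]^{N+1}$, such that
\begin{equation}\label{partition}
\sum_{k,\nu\in\Z}\chi_N(2^{-k}x-\nu\one)=1,\qquad x\notin\Delta .
\end{equation}
One can take the product of a dyadic bump in $|x-x_0\one|$ and a unit bump in $x_0$. We call $\psi$ \emph{regular} if
\[
\|\psi\|_\reg=\sup|\psi|+\sup_{a\in\R,\ \lambda>0}\big\|\chi_N(x)\,\psi(a\one+\lambda x)\big\|_\Ac<\infty .
\]
We call a bounded function $\kappa$ \emph{homogeneous} if it is $C^\infty$ off $\Delta$ and satisfies $\kappa(a\one+\lambda x)=\kappa(x)$ for $a\in\R$ and $\lambda>0$. Homogeneous functions are clearly regular.

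\begin{lemma}\label{regular}
Let $\kappa$ be homogeneous and let $y(x)=(x_{i_0},\dots,x_{i_n})$, with repetitions allowed. Assume that at no point of $\operatorname{supp}\kappa\setminus\Delta$ are all the entries of $y(x)$ equal. If $f\in C^n(\R)$ and $f^{(n)}$ is bounded, then
\[
\|\kappa(x)f^{[n]}(y(x))\|_\reg\leq C\|f^{(n)}\|_\infty .
\]
\end{lemma}

\begin{proof}
Assume $\|f^{(n)}\|_\infty\leq1$. The substitution $f\mapsto\lambda^{-n}f(a+\lambda\,\cdot)$ preserves this bound, so it suffices to estimate $\|\chi_N\kappa f^{[n]}(y)\|_\Ac$. Subtract from $f$ its Taylor polynomial of degree $n-1$ at $0$, and multiply by a smooth cutoff equal to $1$ on $[-4,4]$. This does not change $\chi_N\kappa f^{[n]}(y)$, and now $\|f^{(n-1)}\|_{L^2}+\|f^{(n)}\|_{L^2}\leq C$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
\[
\int(1+|\tau|)^{1/4}\big|\widehat{f^{(n-1)}}(\tau)\big|\,d\tau\leq C.
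\]
By \eqref{HG}, the function $f^{[n-1]}$ of any $n$ entries of $y(x)$ therefore has $\Ac$-norm at most $C$.

Write $\chi_N\kappa=\sum_{a\ne b}\chi_{ab}$, where $\chi_{ab}\in C_c^\infty$ and $y_a\neq y_b$ on the support of $\chi_{ab}$. Then $\chi_{ab}f^{[n]}(y)$ is the product of $\chi_{ab}/(y_a-y_b)\in C_c^\infty$ and a difference of two such functions $f^{[n-1]}$.
\end{proof}

The two planes mentioned in the introduction are
\[
S_-=\{x: x_1=\dots=x_N\},\qquad S_+=\{x: x_0=\dots=x_{N-1}\}.
\]

\begin{theorem}\label{mult}
Let $\psi$ be a regular function on $\R^{N+1}$. Let $p_1,\dots,p_N\in[2,\infty)$ and $p_0\in[2,\infty]$ satisfy $\sum_{l=0}^N1/p_l=1$. Assume that either
\begin{enumerate}[(a)]
\item $p_0<\infty$, or
\item $p_0=\infty$ and $\psi$ vanishes on $(S_-\cup S_+)\setminus\Delta$.
\end{enumerate}
Then, for every Hermitian matrix $A$ and all matrices $X_1,\dots,X_N$,
\[
\|\Gamma^A(\psi)(X_1,\dots,X_N)\|_{p_0'}\leq C\|\psi\|_\reg\prod_{l=1}^N\|X_l\|_{p_l}.
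\]
\end{theorem}

Estimates in the reflexive range, as in (a), are known in several forms \cite{PSS,DLMV,CR}. The new case is (b), where the target is $\Sc^1$. Case (a) contains the following estimates of \cite{PSS}.

\begin{corollary}\label{PSSest}
If $f\in C^n(\R)$ has bounded $n$th derivative and $G=\Gamma^A(f^{[n]})(X_1,\dots,X_n)$, then
\begin{equation}\label{PSSineq}
\|G\|_{3/2}+|\tr G|\leq C\|f^{(n)}\|_\infty\prod_{l=1}^n\|X_l\|_n .
\end{equation}
\end{corollary}

\begin{proof}
For the first term, apply Lemma \ref{regular} and Theorem \ref{mult} with $p_0=3$ and $p_l=3n/2$. For the second, note that $\tr G=\tr\big(\Gamma^A(\psi)(X_1,\dots,X_{n-1})X_n\big)$ with $\psi(x)=f^{[n]}(x_0,\dots,x_{n-1},x_0)$, and take all exponents equal to $n$.
\end{proof}

\section{Martingale estimates for multiple operator integrals}\label{secmart}

This section is devoted to the proof of Theorem \ref{mult}. Let $\Pc_0,\dots,\Pc_r$ be partitions of a finite set $\Omega$, each coarser than the preceding one. Let $\Mc_k$ be the algebra of matrices that are block diagonal for $\Pc_k$, and let $E_k$ be the projection onto $\Mc_k$ that erases the other entries. Put $d_k=E_k-E_{k-1}$ for $1\leq k\leq r$. Kadison's inequality gives
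\begin{equation}\label{Kadison}
(E_kZ)^*\,b\,(E_kZ)\leq E_k(Z^*bZ),\qquad 0\leq b\in\Mc_k .
\end{equation}
An \emph{envelope} is a sequence $0\leq a_0\leq\dots\leq a_r$ with $a_k\in\Mc_k$. A \emph{twist} is a sequence of diagonal unitaries $u_0=I,u_1,\dots,u_r$ such that, for $k\geq1$, the entries of $u_k$ are constant on the cells of $\Pc_{k-1}$. Thus $u_k$ belongs to $\Mc_k$ and commutes with $\Mc_{k-1}$.

The first lemma is a form of Junge's Doob inequality \cite{Ju} with an adapted increasing majorant. The proof uses Cuculescu's projections \cite{Cu} and follows Dirksen's interpolation argument \cite{Di}.

\begin{lemma}\label{Doob}
Let $1<p\leq\infty$, let $\alpha\geq0$ and let $u$ be a twist. There is an envelope $a$ such that $u_k^*E_k(\alpha)u_k\leq a_k$ for all $k$ and $\|a_r\|_p\leq C\|\alpha\|_p$.
\end{lemma}

\begin{proof}
For $p=\infty$ take $a_k=\|\alpha\|_\infty I$. Let $p<\infty$. We first consider a projection $e$ and put $y_k=u_k^*E_k(e)u_k$.

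Given $\lambda>0$, set $q_{-1}=I$ and define recursively
\[
g_k=\chi_{(\lambda,\infty)}\big(q_{k-1}E_k(e)q_{k-1}\big),\qquad q_k=q_{k-1}-g_k .
\]
The $g_k\in\Mc_k$ are mutually orthogonal projections, $q_kE_k(e)q_k\leq\lambda$, and $\lambda\tr g_k\leq\tr(g_ke)$. The projections
\[
\pi_k(\lambda)=\bigvee_{j\leq k}\big(g_j\vee u_j^*g_ju_j\big)\in\Mc_k
\]
increase with $k$, and $\tr\pi_r(\lambda)\leq2\lambda^{-1}\tr e$. Since
\[
u_k^*(I-q_k)u_k=\sum_{j<k}g_j+u_k^*g_ku_k\leq\pi_k(\lambda),
\]
we have $\|y_k^{1/2}(I-\pi_k(\lambda))\|_\infty\leq\lambda^{1/2}$.

Put $\Pi_k^0=0$ and $\Pi_k^i=\bigvee_{1\leq l\leq i}\pi_k(2^{-l})$. Then $\tr\Pi_r^i\leq2^{i+2}\tr e$ and $\|y_k^{1/2}(I-\Pi_k^i)\|_\infty\leq2^{-i/2}$ for $i\geq0$. Decomposing a vector $v$ along the projections $\Pi_k^i-\Pi_k^{i-1}$, we get
\[
\|y_k^{1/2}v\|\leq\sum_{i\geq1}2^{-(i-1)/2}\|\Pi_k^iv\| .
\]
By the Cauchy--Schwarz inequality, $y_k\leq4\sum_{i\geq1}i^22^{-i}\,\Pi_k^i$.

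For a general $\alpha\geq0$, let $e_m=\chi_{(2^m,\infty)}(\alpha)$, so that $\alpha\leq\sum_{m\in\Z}2^me_m$ and $\sum_m2^{mp}\tr e_m\leq C\|\alpha\|_p^p$. Let $\Pi_k^{i,m}$ be the projections associated with $e_m$. Then
\[
a_k=4\sum_{i\geq1}i^22^{-i}\sum_{m\in\Z}2^m\,\Pi_k^{i,m}
\]
is an envelope that dominates $u_k^*E_k(\alpha)u_k$. The matrix $\sum_m2^m\Pi_r^{i,m}$ has at most $\sum_{m\geq l}\tr\Pi_r^{i,m}$ eigenvalues larger than $2^l$, because the terms with $m<l$ have total norm at most $2^l$. Hence
\[
\Big\|\sum_m2^m\Pi_r^{i,m}\Big\|_p^p\leq C\sum_m2^{mp}\tr\Pi_r^{i,m}\leq C2^i\|\alpha\|_p^p .
\]
The lemma follows since $\sum_ii^22^{-i+i/p}<\infty$.
\end{proof}

Envelopes satisfy a Carleson type embedding, in which $Z$ is allowed to be merely bounded.

\begin{lemma}\label{Carleson}
Let $p,q\in[1,\infty]$ and $s\in[2,\infty]$ satisfy $1/p+1/q+2/s=1$. For all envelopes $a,b$ and every matrix $Z$,
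\[
\sum_{k=1}^r\tr\big(b_k\,(d_kZ)\,a_k\,(d_kZ)^*\big)\leq C\|a_r\|_p\|b_r\|_q\|Z\|_s^2 .
\]
\end{lemma}

\begin{proof}
If $p=\infty$ we replace every $a_k$ by $\|a_r\|_\infty I$, and we do the same with $b$ if $q=\infty$. For positive $x,y$ put $\langle x,y\rangle_Z=\tr(xZyZ^*)=\|x^{1/2}Zy^{1/2}\|_2^2$. Let $\delta a_0=a_0$ and $\delta a_j=a_j-a_{j-1}$, and define $\delta b_j$ likewise. Then
\[
\langle b_k,a_k\rangle_{d_kZ}\leq\sum_{j\leq k}\langle b_j,\delta a_j\rangle_{d_kZ}+\sum_{j\leq k}\langle\delta b_j,a_j\rangle_{d_kZ}.
\]
Passing to $Z^*$ exchanges the roles of the two sums, so we treat only the first.

For $k>j$ we have $b_j^{1/2}(d_kZ)(\delta a_j)^{1/2}=d_k\big(b_j^{1/2}Z(\delta a_j)^{1/2}\big)$. By orthogonality in $\Sc^2$,
\[
\sum_j\sum_{k>j}\langle b_j,\delta a_j\rangle_{d_kZ}\leq\sum_j\langle b_r,\delta a_j\rangle_Z=\langle b_r,a_r\rangle_Z ,
\]
and H\"older's inequality applies.

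The terms with $j=k\geq1$ remain. They vanish if $p=\infty$, so let $p<\infty$ and write $b_k=b_{k-1}+\delta b_k$. The $\ell^p$-norm of $(\|\delta a_k\|_p)_k$ is at most $\|a_r\|_p$, because the $\delta a_k$ are positive, and the same holds for $b$. The $\ell^s$-norm of $(\|d_kZ\|_s)_k$ is at most $2\|Z\|_s$, by interpolation between $s=2$ and $s=\infty$. H\"older's inequality thus bounds $\sum_k\langle\delta b_k,\delta a_k\rangle_{d_kZ}$ as required.

Finally, let $\gamma=Z^*b_rZ$. Lemma \ref{Doob} provides $c\geq E_k(\gamma)$ for all $k$, with $\|c\|_{p'}\leq C\|b_r\|_q\|Z\|_s^2$. By \eqref{Kadison},
\[
(d_kZ)^*b_{k-1}(d_kZ)\leq2E_k(\gamma)+2E_{k-1}(\gamma)\leq4c .
\]
Hence $\sum_k\langle b_{k-1},\delta a_k\rangle_{d_kZ}\leq4\tr(ca_r)\leq4\|c\|_{p'}\|a_r\|_p$.
\end{proof}

The next lemma is the martingale model of Theorem \ref{mult}. Alternating Kadison's and Doob's inequalities, as we do in its proof, is also the method behind the multilinear maximal inequality of \cite[Section 4.3]{HLRW}.

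\begin{lemma}\label{model}
Let $p_1,\dots,p_N\in[2,\infty)$ and $p_0\in[2,\infty]$ satisfy $\sum_l1/p_l=1$, and let $0\leq i<j\leq N$. If $i=0$ and $p_0=\infty$, assume that $2\leq j\leq N-1$. Given matrices $Z_0,\dots,Z_N$, put $Z_{l,k}=d_kZ_l$ for $l\in\{i,j\}$ and $Z_{l,k}=E_kZ_l$ otherwise. Then, for all twists $u^0,\dots,u^N$,
\[
\sum_{k=1}^r\big|\tr\big(Z_{0,k}u^0_kZ_{1,k}u^1_k\cdots Z_{N,k}u^N_k\big)\big|\leq C\prod_{l=0}^N\|Z_l\|_{p_l}.
\]
\end{lemma}

\begin{proof}
We may assume that $\|Z_l\|_{p_l}=1$ for all $l$. Represent $Z_0,\dots,Z_N$ by consecutive arcs of lengths $1/p_l$ on a circle of length $1$. Let $g,g'$ be the lengths of the two gaps between the arcs of $Z_i$ and $Z_j$. Since $p_i,p_j\geq2$, there is $\tau\in[0,1]$ with $\tau(g+g')=1/2-1/p_i$. Prolong the arc of $Z_i$ into the gaps by flanks of lengths $\tau g$ and $\tau g'$. This produces a half circle. The other half consists of the arc of $Z_j$ and two more flanks.

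Each of the four flanks has length less than $1/2$. This is clear for a flank adjacent to an arc of positive length. If $p_i=\infty$, it follows from $\tau g+\tau g'=1/2$, because the assumption on $j$ gives $g,g'>0$.

We cut the cyclic product at the two ends of the half circles. If an end lies inside the arc of some $Z_l$, it splits $1/p_l$ into $1/q_1+1/q_2$. By polar decomposition, $Z_l=Y_1Y_2$ with $\|Y_1\|_{q_1}=\|Y_2\|_{q_2}=1$. The operator Cauchy--Schwarz inequality gives
\[
E_kZ_l=E_k(Y_1Y_1^*)^{1/2}\,y_k\,E_k(Y_2^*Y_2)^{1/2},\qquad\|y_k\|_\infty\leq1,
\]
and we cut at $y_k$. In this way the $k$th trace is bounded by
\[
\|U_k(d_kZ_i)V_k^*\|_2\;\|U'_k(d_kZ_j)V_k'^*\|_2 .
\]
Each of $U_k,V_k,U_k',V_k'$ corresponds to one flank and has the form
\[
B_k\,v_k^0\,E_k(W_1)\,v_k^1\cdots E_k(W_m)\,v_k^m .
\]
Here the $v^l$ are twists, each $W_l$ is one of $Z_0,\dots,Z_N$ or its adjoint, and $B_k$ is $I$ or one of the square roots above.

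If the flank of $U$ has length $w$, we claim that $U_k^*U_k\leq b_k$ for an envelope $b$ with $\|b_r\|_{1/(2w)}\leq C$. For $m=0$ this is Lemma \ref{Doob}. To append one more factor, use \eqref{Kadison}:
\[
v_k^*\,E_k(W)^*\,b_k\,E_k(W)\,v_k\leq v_k^*\,E_k(W^*b_rW)\,v_k .
\]
Then apply H\"older's inequality to $W^*b_rW$ and use Lemma \ref{Doob} again. Every exponent that occurs is larger than $1$, because $w<1/2$. This proves the claim.

In the same way $V_k^*V_k\leq a_k$ for an envelope $a$, and so
\[
\|U_k(d_kZ_i)V_k^*\|_2^2\leq\tr\big(b_k(d_kZ_i)a_k(d_kZ_i)^*\big).
\]
The half circle has length $1/2$, so the exponents satisfy the hypothesis of Lemma \ref{Carleson} with $s=p_i$. Thus $\sum_k\|U_k(d_kZ_i)V_k^*\|_2^2\leq C$. The same holds for the other half, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
Assume $\|\psi\|_\reg\leq1$. Let $Z_l=X_l$ for $l\geq1$, let $Z_0$ be a further matrix, and normalize $\|Z_l\|_{p_l}=1$ for all $l$. By duality we must bound
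\[
\Lambda(\psi)=\tr\big(Z_0\,\Gamma^A(\psi)(Z_1,\dots,Z_N)\big).
\]
The restriction of $\psi$ to $\Delta$ involves only the compressions of the $Z_l$ to the eigenspaces of $A$. It contributes at most $1$, by H\"older's inequality. We may therefore assume $\psi=0$ on $\Delta$.

\emph{Step 1: localization.} Consider the two dyadic systems whose intervals of generation $k$ are $2^k([0,1)+\nu)$ and $2^k([0,1)+\nu+(-1)^k/3)$, $\nu\in\Z$. A closed interval of length less than $2^k/3$ lies in an interval of generation $k$ of one of them. Hence each term of \eqref{partition} is supported in $I^{N+1}$ for an interval $I$ of length $2^{k+5}$ from one of the systems, and a given $I$ receives at most $32$ terms.

It is thus enough to treat a sum $\sum_I\psi_I$ over one system $\Dc=\bigcup_k\Dc_k$. For $I\in\Dc_k$, the function $\psi_I$ is supported in $I^{N+1}$ and satisfies
\[
\psi_I(x)=\int e^{i2^{-k}\xi\cdot x}\,d\mu_I(\xi),\qquad\int(1+|\xi|)^{1/4}d|\mu_I|(\xi)\leq C .
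\]
It vanishes on $\Delta$, and in case (b) on $S_-\cup S_+$. Only finitely many $\psi_I$ are nonzero somewhere on $\sigma(A)^{N+1}$, and we replace the others by $0$.

\emph{Step 2: discretization.} Let $[x]_k$ be obtained from $x$ by moving each coordinate to the left endpoint of its interval in $\Dc_k$. For $I\in\Dc_k$ and $m\geq1$ put
\[
\psi_{I,m}(x)=\chi_{I^{N+1}}(x)\big(\psi_I([x]_{k-m})-\psi_I([x]_{k-m+1})\big).
\]
Since $[x]_k\in\Delta$ for $x\in I^{N+1}$, we have $\psi_I=\sum_{m\geq1}\psi_{I,m}$. We regard $\psi_{I,m}$ as a function of $N+1$ intervals of $\Dc_{k-m}$ contained in $I$, and we measure it in the projective tensor product of the corresponding $\ell^\infty$ spaces. Changing one variable at a time shows that the difference of the two exponentials of frequency $\xi$ has norm at most $C\min(1,2^{-m}|\xi|)$. So $\psi_{I,m}$ has norm at most $C2^{-m/4}$.

For $x\in I^{N+1}$, let $\Sigma(x)$ be the set of $l\in\{0,\dots,N\}$ such that $x_{l-1}$ and $x_l$ lie in different intervals of $\Dc_{k-m}$, where $x_{-1}=x_N$. This set cannot have exactly one element. If it is empty, then $\psi_{I,m}(x)=0$. In case (b), $\psi_{I,m}(x)$ also vanishes when $\Sigma(x)$ is $\{0,1\}$ or $\{0,N\}$, because both rounded points then lie in $S_-$ or both lie in $S_+$. Every other possible value $\Sigma$ of $\Sigma(x)$ contains a pair $i<j$ allowed in Lemma \ref{model}. Fix such a set $\Sigma$ and such a pair, and let
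\[
\psi_{I,m}^\Sigma=\psi_{I,m}\,\chi_{\{\Sigma(x)=\Sigma\}}.
\]
The indicator that two variables lie in the same interval has projective norm $1$, as one sees by averaging over random signs. So $\psi^\Sigma_{I,m}$ has projective norm at most $C2^{-m/4}$. It is consequently $C2^{-m/4}$ times a convex combination of tensor products of unimodular functions that are constant on the intervals of $\Dc_{k-m}$.

\emph{Step 3: summation.} Fix $m$ and restrict $k$ to one residue class modulo $m$. The corresponding generations $\Dc_k$ induce nested partitions of $\Omega$. We renumber a sufficiently long finite stretch of them as $\Pc_0,\dots,\Pc_r$.

The symbol $\sum_{I\in\Dc_k}\psi_{I,m}^\Sigma$ is supported where all the variables lie in one interval of $\Dc_k$ and $i,j\in\Sigma(x)$. When computing $\Lambda$ on it, we may therefore replace each $Z_l$ by the matrix $Z_{l,k}$ of Lemma \ref{model}. These matrices are block diagonal. Choose the unimodular functions independently for the different intervals $I$ and glue them together. This yields random twists $u^0,\dots,u^N$, and the value of $\Lambda$ on the sum over our residue class is
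\[
C2^{-m/4}\;\mathbb E\sum_{k=1}^r\tr\big(Z_{0,k}u_k^0\cdots Z_{N,k}u_k^N\big).
\]
By Lemma \ref{model}, its modulus is at most $C2^{-m/4}$. Summing over $\Sigma$, over the $m$ residue classes and over $m$, we obtain $|\Lambda(\psi)|\leq C\sum_mm2^{-m/4}<\infty$.
\end{proof}

\section{Approximation of Taylor remainders and the trace formula}\label{sectrace}

Here is the first main result. The remainder in it is that of Definition \ref{defR} below.

\begin{theorem}\label{ThmA}
Let $A$ be a selfadjoint operator in $\Hc$. There are finite rank projections $P_j$, converging strongly to $I$, such that for every $K=K^*\in\Sc^n$ and every $f\in W^n$,
\[
\lim_{j\to\infty}\tr\big(P_jR_n(f;A,K)\big)=\int_\R f^{(n)}(t)\,\eta_n(t)\,dt .
\]
In particular, \eqref{TF} holds whenever $R_n(f;A,K)\in\Sc^1$.
\end{theorem}

We begin with standard facts about $f\in C_c^\infty(\R)$; see \cite{Pe06,ST}. Write $f^{(n)}(x)=\int e^{i\tau x}g(\tau)\,d\tau$. For selfadjoint operators $A_0,\dots,A_n$ and bounded $X_l$, the multiple operator integral $\Gamma^{A_0,\dots,A_n}(f^{[n]})(X_1,\dots,X_n)$ equals
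\begin{equation}\label{Duhamel}
\int_\R\int_{\Theta_n}e^{i\tau\theta_0A_0}X_1e^{i\tau\theta_1A_1}\cdots X_ne^{i\tau\theta_nA_n}\,d\theta\,g(\tau)\,d\tau .
\end{equation}
We abbreviate $\Gamma^{A,\dots,A}$ to $\Gamma^A$. The map $F(B)=f(A+B)$ is smooth on the bounded selfadjoint operators, and $F^{(n)}(B)[X_1,\dots,X_n]$ is the sum of $\Gamma^{A+B}(f^{[n]})$ over all orderings of $X_1,\dots,X_n$. The perturbation formula for multiple operator integrals, applied in the second variable, gives
\begin{equation}\label{remMOI}
R_n(f;A,K)=\Gamma^{A,A+K,A,\dots,A}(f^{[n]})(K,\dots,K).
\end{equation}

If $X_l\in\Sc^n$, then \eqref{Duhamel} belongs to $\Sc^1$. By dominated convergence, it is continuous in $\Sc^1$ when the $A_l$ converge in the strong resolvent sense and the $X_l$ converge in $\Sc^n$. Every selfadjoint operator is a strong resolvent limit of finite rank ones. Hence \eqref{PSSineq} remains true on $\Hc$ for $f\in C_c^\infty(\R)$. Apply it to $A\oplus B$, with $X_1$ and $X_2$ in the two off-diagonal corners and the other $X_l$ in the first corner. We get
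\begin{equation}\label{tracemixed}
\big|\tr\,\Gamma^{A,B,A,\dots,A}(f^{[n]})(X_1,\dots,X_n)\big|\leq C\|f^{(n)}\|_\infty\prod_{l=1}^n\|X_l\|_n .
\end{equation}

\begin{lemma}\label{Lip}
Let $f\in C_c^\infty(\R)$, let $K,L,L'\in\Sc^n$ be selfadjoint, and put $G=R_n(f;A+L,K+L')-R_n(f;A,K)$. Then
\[
\|G\|_{3/2}+|\tr G|\leq C\|f^{(n)}\|_\infty\big(\|L\|_n+\|L'\|_n\big)\big(\|K\|_n+\|L'\|_n\big)^{n-1}.
\]
\end{lemma}

\begin{proof}
Consider the map $(B,M)\mapsto F(B+M)-\sum_{k<n}F^{(k)}(B)[M,\dots,M]/k!$. By Taylor's formula for $F'$, its derivative in the direction $(L,L')$ is
\[
\int_0^1\frac{(1-\theta)^{n-2}}{(n-2)!}F^{(n)}(B+\theta M)[M,\dots,M,L+L']\,d\theta-\frac{F^{(n)}(B)[M,\dots,M,L]}{(n-1)!}.
\]
Integrate it along the segment from $(0,K)$ to $(L,K+L')$ and use \eqref{PSSineq}.
\end{proof}

The next lemma is the classical Weyl--von Neumann construction, with a bound on the rank.

\begin{lemma}\label{WvN}
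There are finite rank projections $P_j\to I$ strongly, and finite rank selfadjoint operators $L_j$, such that $A_j=A-L_j$ commutes with $P_j$ and $\|L_j\|_2(1+\|P_j\|_3)\to0$.
\end{lemma}

\begin{proof}
Let $(v_i)$ be an orthonormal basis of $\Hc$ and let $E^A$ be the spectral measure of $A$. Divide $[-j,j)$ into $M$ equal intervals $J$. Let $P_j$ be the projection onto the span of the vectors $E^A(J)v_i$ with $i\leq j$. Its range contains $E^A([-j,j))v_i$ for $i\leq j$, so $P_j\to I$ strongly for any choice of $M=M_j$.

The projection $P_j$ has rank at most $jM$ and commutes with each $E^A(J)$. Therefore $Q=(I-P_j)AP_j$ has norm at most $2j/M$. Put $L_j=Q+Q^*$. Then $A-L_j$ commutes with $P_j$, and
\[
\|L_j\|_2\leq4j^{3/2}M^{-1/2},\qquad\|P_j\|_3\leq(jM)^{1/3}.
\]
It remains to choose $M_j$ large enough.
\end{proof}

We now extend the remainder to $W^n$. Every $f\in W^n$ admits a sequence $f_i\in C_c^\infty(\R)$ such that $f_i^{(n)}\to f^{(n)}$ in the $w^*$-topology of $L^\infty(\R)$. To construct one, subtract the Taylor polynomial of degree $n-1$ at $0$, multiply by a smooth cutoff dilated by the factor $i$, and mollify. For any such sequence, the norms $\|f_i^{(n)}\|_\infty$ are bounded, and $f_i\to f$ locally in $C^{n-1}$ modulo polynomials of degree less than $n$. For matrices, \eqref{rem} involves only divided differences of order less than $n$ and vanishes on these polynomials. So the matrix remainders of $f_i$ converge to that of $f$.

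Let $K_j=P_jKP_j$. The operator $R_n(f_i;A_j,K_j)$ is a matrix remainder on $P_j\Hc$, extended by $0$. By Lemma \ref{Lip}, it converges to $R_n(f_i;A,K)$ in $\Sc^{3/2}$ as $j\to\infty$, uniformly in $i$. The two limits may therefore be exchanged.

\begin{definition}\label{defR}
For $f\in W^n$ we set
\begin{equation}\label{limits}
R_n(f;A,K)=\lim_iR_n(f_i;A,K)=\lim_jR_n(f;A_j,K_j),
\end{equation}
where both limits are taken in $\Sc^{3/2}$.
\end{definition}

This operator depends on neither of the two approximations, and the first limit shows that it respects direct sums.

\begin{remark}
The definition agrees with the earlier ones. Suppose that $A$ is bounded or that $f',\dots,f^{(n-1)}$ are bounded. By \cite[Section 3]{Co}, the derivatives in \eqref{rem} exist in $\Sc^n$, and \eqref{rem} is the difference of two multiple operator integrals with symbol $f^{[n-1]}$. For the sequence constructed above, $f_i^{[n-1]}$ converges boundedly and pointwise on the relevant spectra to $f^{[n-1]}$, up to a constant that cancels in the difference. The $w^*$-continuity of multiple operator integrals \cite[Section 2]{Co} then identifies \eqref{rem} with \eqref{limits}. If $f$ is $n$ times differentiable, the same argument with $f^{[n]}$ identifies \eqref{limits} with $\Gamma^{A+K,A,\dots,A}(f^{[n]})(K,\dots,K)$, the operator used in \cite{CLSS} for $n=2$.
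\end{remark}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Take $P_j$, $L_j$ and $A_j$ from Lemma \ref{WvN}. First let $f\in C_c^\infty(\R)$, and put $R=R_n(f;A,K)$ and $R_j=R_n(f;A_j,K)$. We have
\[
\tr\big((I-P_j)R\big)=\tr(R-R_j)-\tr\big(P_j(R-R_j)\big)+\tr\big((I-P_j)R_j\big).
\]
By Lemma \ref{Lip} and H\"older's inequality, the first two terms are bounded by
\[
C\|f^{(n)}\|_\infty\,\|L_j\|_2\,(1+\|P_j\|_3)\,\|K\|_n^{n-1}.
\]
Since $P_j$ commutes with $A_j$, formulas \eqref{Duhamel} and \eqref{remMOI} give
\[
(I-P_j)R_j=\Gamma^{A_j,A_j+K,A_j,\dots,A_j}(f^{[n]})\big((I-P_j)K,K,\dots,K\big).
\]
By \eqref{tracemixed}, the third term is thus bounded by $C\|f^{(n)}\|_\infty\|(I-P_j)K\|_n\|K\|_n^{n-1}$. Formula \eqref{TF} is known for $f\in C_c^\infty(\R)$. Hence there are numbers $\varepsilon_j\to0$, independent of $f$, such that
\[
\Big|\tr\big(P_jR_n(f;A,K)\big)-\int_\R f^{(n)}(t)\,\eta_n(t)\,dt\Big|\leq\varepsilon_j\|f^{(n)}\|_\infty .
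\]

For $f\in W^n$, apply this to $f_i$ and let $i\to\infty$. Both terms on the left converge, because $P_j$ has finite rank and $\eta_n\in L^1(\R)$. Letting $j\to\infty$ proves the first assertion. The second follows because $\tr(P_jR)\to\tr R$ for every $R\in\Sc^1$.
\end{proof}

\section{The optimal class of functions}\label{secclass}

We turn to the second main result, which is followed by two propositions on the size of the resulting class. For $t\in\R$ let
\[
\phi_t(s,u)=f^{[n]}(s,t,\dots,t,u),\qquad s,u\in\R\setminus\{t\}.
\]

\begin{theorem}\label{ThmB}
For $f\in W^n$ the following are equivalent.
\begin{enumerate}[(i)]
\item $R_n(f;A,K)\in\Sc^1$ for every selfadjoint $A$ and every $K=K^*\in\Sc^n$.
\item There is a constant $c$ such that $\|R_n(f;A,K)\|_1\leq c\|K\|_n^n$ for all such $A$ and $K$.
\item $\sup_t\|\phi_t\|_\sm<\infty$.
\item $[f]_n<\infty$, where $[f]_n$ is defined in \eqref{crit}.
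\end{enumerate}
In this case \eqref{TF} holds for all $A$ and $K$, and the best constant in (ii) satisfies
\[
c\asymp\|f^{(n)}\|_\infty+\sup_t\|\phi_t\|_\sm\asymp\|f^{(n)}\|_\infty+[f]_n .
\]
\end{theorem}

We denote by $\Kc_n$ the class described by the theorem. For $n=2$, the factorization \eqref{facto} visibly implies (iii), so the theorem contains \cite[Theorem 5.1]{CLSS}.

The proof requires three lemmas and a reduction to the bilinear case. The lower bound in the first lemma uses an orthogonal system adapted to $c$, built in the manner of Alpert's multiwavelets \cite{Al}.

\begin{lemma}\label{maxmatrix}
Let $M=2^L$, let $c\in\mathbb C^M$ and let $Q=[c_{\max(i,j)}]_{i,j=1}^M$. Then
\[
M^{-1}\|Q\|_1\leq\|c\|_\infty+3\,\osc(c),\qquad\osc(c)\leq16\|c\|_\infty+32M^{-1}\|Q\|_1 .
\]
\end{lemma}

\begin{proof}
For a dyadic block $I$, put $v_I=\sum_{i\in I}|c_i-c_I|^2$ and $a_I=(|I|v_I)^{1/2}$, so that $M\osc(c)=\sum_Ia_I$. Let $I_0=\{1,\dots,M\}$, and let $I_-$ and $I_+$ be the left and right halves of $I$.

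\emph{Upper bound.} Let $B_I$ be the symmetric matrix with entry $c_i-c_I$ at $(i,j)$ and at $(j,i)$ for $i\in I_+$ and $j\in I_-$, and with zeros elsewhere. It is a sum of two rank one matrices, and $\|B_I\|_1\leq\sqrt2\,a_I$. The $(i,j)$ entry of $Q-\sum_IB_I$ is the mean of $c$ on the smallest block containing $i$ and $j$. Hence
\[
Q-\sum_IB_I=c_{I_0}\,\chi_{I_0}\otimes\chi_{I_0}+\sum_{|I|\geq2}\sum_\pm(c_{I_\pm}-c_I)\,\chi_{I_\pm}\otimes\chi_{I_\pm}.
\]
Since $\sum_\pm|I_\pm||c_{I_\pm}-c_I|\leq a_I$, the first inequality follows.

\emph{Lower bound.} Repeating every term of $c$ twice changes neither $\osc(c)$ nor $M^{-1}\|Q\|_1$, so we may assume that $L$ is even. We have $a_{I_-}+a_{I_+}\leq a_I$. Therefore $M\osc(c)\leq2\sum'_Ia_I$, where $\sum'$ runs over the blocks of length $4^k$, $k\geq1$.

Let $J_1,\dots,J_4$ be the consecutive quarters of such a block $I$, and put $\mu_I=\min(a_{J_2},a_{J_4})$. If $\mu_I>0$, define
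\[
\varphi_I=\chi_{J_1}-\chi_{J_3},\qquad e_I=\frac{(c-c_{J_2})\chi_{J_2}}{v_{J_2}}-\frac{(c-c_{J_4})\chi_{J_4}}{v_{J_4}} .
\]
The $\varphi_I$ are mutually orthogonal. So are the $e_I$. Indeed, $e_I$ is orthogonal to $\chi_I$ and to $c\chi_I$, and on $I$ each vector $e_{I'}$ with $I'\supsetneq I$ is a linear combination of these two.

The vector $Q\varphi_I$ vanishes on $J_4$, and on $J_2$ it equals $|J_1|c$ plus a constant. Thus $\langle Q\varphi_I,e_I\rangle=|J_1|$. Moreover $\|\varphi_I\|^2=2|J_1|$ and $\|e_I\|^2\leq2|J_1|/\mu_I^2$. Consequently
\[
\|Q\|_1\geq\sum_{\mu_I>0}\frac{|\langle Q\varphi_I,e_I\rangle|}{\|\varphi_I\|\,\|e_I\|}\geq\frac12{\sum_I}'\mu_I .
\]

On the other hand, $a_I^2\geq4\sum_ka_{J_k}^2$, so any three of the $a_{J_k}$ add up to at most $\frac{\sqrt3}2a_I\leq\frac78a_I$. This gives
\[
\frac{a_I}8\leq\mu_I+\Big(a_I-\sum_{k=1}^4a_{J_k}\Big).
\]
When we sum over $I$, the terms in parentheses telescope to $a_{I_0}\leq M\|c\|_\infty$. Hence $\sum'_Ia_I\leq16\|Q\|_1+8M\|c\|_\infty$, which proves the second inequality.
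\end{proof}

We write $s\vee u$ for the larger of two elements of a totally ordered set. On $\R^*$ it always refers to the order $\preceq$.

\begin{lemma}\label{maxSchur}
Let $m$ be a bounded function on a totally ordered set. Then
\[
\|m(s\vee u)\|_\sm\asymp\|m\|_\infty+\sup\,\osc\big(m(s_1),\dots,m(s_{2^L})\big),
\]
where the supremum is taken over all $L$ and all nondecreasing sequences $(s_i)$.
\end{lemma}

\begin{proof}
Let $z\geq0$ be a finitely supported unit vector with $z_s^2=k_s2^{-L}$ for some integers $k_s$. List the points in increasing order, repeating $s$ exactly $k_s$ times, and let $c$ be the sequence of values of $m$. The matrix $[m(s\vee u)z_sz_u]$ has the same nonzero singular values as $2^{-L}[c_{\max(i,j)}]$. Such vectors $z$ are dense among the nonnegative unit vectors.

Any two unit vectors $v,w$ are bounded entrywise by $\sqrt2\,z$, where $z^2=(|v|^2+|w|^2)/2$. So $\|m(s\vee u)\|_\sm$ lies between the supremum of the numbers $2^{-L}\|[c_{\max(i,j)}]\|_1$ and twice that supremum. It is also at least $\|m\|_\infty$. Now apply Lemma \ref{maxmatrix}.
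\end{proof}

Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We agree that $\zeta(x/0)=0$ for all $x\geq0$. For $f\in C^n(\R)$, put $m(s,t)=f^{[n]}(s,t,\dots,t)$ and
\[
\Phi(s,t,u)=m(s,t)\,\zeta\Big(\frac{|u-t|}{|s-t|}\Big)+m(u,t)\,\zeta\Big(\frac{|s-t|}{|u-t|}\Big).
\]
Let $\Phi_t$ be the restriction of $\Phi(\cdot,t,\cdot)$ to $s,u\neq t$.

\begin{lemma}\label{annuli}
Let $f\in C^n(\R)$ have bounded $n$th derivative. Uniformly in $t$, the following two functions on $\R^*\times\R^*$ have Schur multiplier norm at most $C\|f^{(n)}\|_\infty$:
\[
T_tf(s\vee u)\,\chi_{\{\ell(s)=\ell(u)\}},\qquad\Phi_t(t+s,t+u)-T_tf(s\vee u).
\]
\end{lemma}

\begin{proof}
Assume $\|f^{(n)}\|_\infty\leq1$. Then $|T_tf|\leq1$ and
\[
|h\,(T_tf)'(h)|=\big|f^{[n]}(t+h,t+h,t,\dots,t)-T_tf(h)\big|\leq2 .
\]
So $T_tf$ has variation at most $C$ on each annulus $\{\ell(h)=k\}$. The identity
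\[
c_{\max(i,j)}=c_M+\sum_{l<M}(c_l-c_{l+1})\chi_{\{i\leq l\}}\chi_{\{j\leq l\}}
\]
bounds each diagonal block, and this proves the first estimate.

The second function vanishes when $|\ell(s)-\ell(u)|\geq2$. It is therefore enough to bound each of its two terms on a block $\{\ell(s)=k,\ \ell(u)=k'\}$ with $|k-k'|\leq1$. If $k\ne k'$, then $T_tf(s\vee u)$ depends on only one variable, and the case $k=k'$ was treated above. On the block, the two factors $\zeta$ in $\Phi_t$ coincide with fixed $C_c^\infty$ functions of $\log|u|-\log|s|$. They are bounded multipliers by Fourier inversion.
\end{proof}

The following proposition reduces the problem of order $n$ to a bilinear one.

\begin{proposition}\label{reduction}
Let $1\leq q\leq n-1$, and let $p_1,\dots,p_n\in[2,\infty)$ satisfy $\sum_{l\leq q}1/p_l=\sum_{l>q}1/p_l=1/2$. Put
\[
a_-=|x_0-x_q|,\quad a_+=|x_n-x_q|,\quad\rho_-^2=\sum_{l<q}|x_l-x_q|^2,\quad\rho_+^2=\sum_{l>q}|x_l-x_q|^2,
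\]
and $\theta_\pm=\zeta(\rho_\pm/a_\pm)$. Let $A$ be a Hermitian matrix, let $\|X_l\|_{p_l}\leq1$, and set
\[
U=\Gamma^A(\theta_-)(X_1,\dots,X_q),\qquad V=\Gamma^A(\theta_+)(X_{q+1},\dots,X_n).
\]
Then $\|U\|_2,\|V\|_2\leq C$. Moreover, for every $f\in C^n(\R)$ with bounded $n$th derivative,
\[
\big\|\Gamma^A(f^{[n]})(X_1,\dots,X_n)-\Gamma^A(\Phi)(U,V)\big\|_1\leq C\|f^{(n)}\|_\infty .
\]
\end{proposition}

\begin{proof}
The functions $\theta_-$ and $\theta_+$ are homogeneous in $(x_0,\dots,x_q)$ and in $(x_q,\dots,x_n)$ respectively. Theorem \ref{mult}(a) with $p_0=2$ thus bounds $U$ and $V$. Assume $\|f^{(n)}\|_\infty\leq1$ and let
\[
\psi_-=m(x_0,x_q)\,\theta_-\,\zeta(\rho_+/a_-),\qquad\psi_+=m(x_n,x_q)\,\theta_+\,\zeta(\rho_-/a_+).
\]
The factor $\theta_-\zeta(\rho_+/a_-)$ is homogeneous on $\R^{n+1}$, and off $\Delta$ its support lies in $\{a_->0\}$. By Lemma \ref{regular}, $\|\psi_-\|_\reg\leq C$, and the same bound holds for $\psi_+$ and $f^{[n]}$.

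On $S_-\setminus\Delta$ we have $\rho_-=a_->0$ and $\rho_+=a_+=0$, so $\psi_-=f^{[n]}$ and $\psi_+=0$ there. On $S_+\setminus\Delta$ the roles are reversed. Theorem \ref{mult}(b) gives
\[
\big\|\Gamma^A(f^{[n]}-\psi_--\psi_+)(X_1,\dots,X_n)\big\|_1\leq C .
\]
By symmetry, it remains to compare the contribution of $\psi_-$ with that of the first term of $\Phi$.

Let $\widetilde U=\Gamma^A(m)(U)$, so that $\|\widetilde U\|_2\leq C$. Regarding $\zeta(\rho_+/a_-)$ as a function of $(x_0,x_q,\dots,x_n)$, we have
\[
\Gamma^A(\psi_-)(X_1,\dots,X_n)=\Gamma^A\big(\zeta(\rho_+/a_-)\big)(\widetilde U,X_{q+1},\dots,X_n).
\]
We split this symbol as
\[
\zeta(\rho_+/a_-)=\theta_+\,\zeta(a_+/a_-)+(1-\theta_+)+\beta ,
\]
where
\[
\beta=\zeta(\rho_+/a_-)-1+\theta_+\big(1-\zeta(a_+/a_-)\big).
\]
The first part produces exactly the first term of $\Gamma^A(\Phi)(U,V)$. The second produces $\widetilde U(X_{q+1}\cdots X_n-V)$, a product of two matrices with bounded $\Sc^2$-norms.

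The function $\beta$ vanishes where $\rho_+<a_-$, because $a_+\leq\rho_+$. It is smooth where $\rho_+>0$, because there $\theta_+$ vanishes near $a_+=0$. Hence $\beta$ is homogeneous in $(x_0,x_q,\dots,x_n)$, and it is zero if $x_0\neq x_q=\dots=x_n$. If $x_0=x_q=\dots=x_{n-1}\neq x_n$, then $a_-=0$ and $\theta_+=1$, so again $\beta=0$. Theorem \ref{mult}(b), with exponents $(2,p_{q+1},\dots,p_n)$, bounds the third part in $\Sc^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
For $0<\varepsilon\leq\infty$, let $c_\varepsilon(f)\in[0,\infty]$ be the best constant in (ii) when $A$ and $K$ are Hermitian matrices of any size with $\|K\|_n\leq\varepsilon$. We first show that, with constants independent of $\varepsilon$,
\begin{equation}\label{equiv}
c_\varepsilon(f)\asymp\|f^{(n)}\|_\infty+\sup_t\|\phi_t\|_\sm\asymp\|f^{(n)}\|_\infty+[f]_n .
\end{equation}
Each of these three quantities is, up to a factor $2$, the supremum of a translation invariant family of seminorms that are continuous for local $C^{n-1}$ convergence. Such a supremum does not increase under mollification and is lower semicontinuous. It is therefore the limit of its values on the mollifications of $f$, and we may assume in \eqref{equiv} that $f$ is smooth.

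Let $\mu$ be the best constant in the matrix inequality
\[
\|\Gamma^A(f^{[n]})(X_1,\dots,X_n)\|_1\leq\mu\prod_{l=1}^n\|X_l\|_n,
\]
and let $\nu=\|f^{(n)}\|_\infty+\sup_t\|\Phi_t\|_\sm$. Lemmas \ref{maxSchur} and \ref{annuli} give $\nu\asymp\|f^{(n)}\|_\infty+[f]_n$.

\emph{Step 1: $\mu\leq C\nu$.} The matrices $U$ and $V$ of Proposition \ref{reduction} have no entries between equal eigenvalues of $A$. So \eqref{slices} gives $\|\Gamma^A(\Phi)(U,V)\|_1\leq C\nu$. Thus $\Gamma^A(f^{[n]})$ maps $\Sc^{p_1}\times\dots\times\Sc^{p_n}$ into $\Sc^1$ with norm at most $C\nu$, for all the exponents allowed in that proposition. If $n$ is even, we may take $p_l=n$. If $n=2q+1$, take
\[
\frac1{p_l}=\frac1{2q}\ \ (l\leq q),\qquad\frac1{p_{q+1}}=\frac1n,\qquad\frac1{p_l}=\frac1q\Big(\frac12-\frac1n\Big)\ \ (l>q+1).
\]
This tuple and its reversal are both allowed, and their midpoint is $(1/n,\dots,1/n)$. Multilinear complex interpolation finishes the step.

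\emph{Step 2: $\nu\leq C(\|f^{(n)}\|_\infty+\sup_t\|\phi_t\|_\sm)\leq C\mu$.} Matrices of size one show that $\|f^{(n)}\|_\infty\leq n!\,\mu$. Let $A$ have the eigenvalue $t$, with unit eigenvector $e$, together with finitely many other simple eigenvalues. Let $v,w$ be unit vectors orthogonal to $e$. Take $X_1=ve^*$, $X_n=ew^*$, and $X_l=ee^*$ for $1<l<n$. Then
\[
\Gamma^A(f^{[n]})(X_1,\dots,X_n)=[\phi_t(s,u)v_s\overline{w_u}],
\]
so $\|\phi_t\|_\sm\leq\mu$. For these matrices, and any allowed exponents, Proposition \ref{reduction} has $U=X_1$ and $V=X_n$. It yields $\|\phi_t-\Phi_t\|_\sm\leq C\|f^{(n)}\|_\infty$.

\emph{Step 3: $c_\varepsilon(f)\asymp\mu$.} Taylor's formula reads
\[
R_n(f;A,K)=n\int_0^1(1-\theta)^{n-1}\,\Gamma^{A+\theta K}(f^{[n]})(K,\dots,K)\,d\theta ,
\]
so $c_\varepsilon(f)\leq\mu$. Replacing $K$ by $\delta K$ and letting $\delta\to0$, we also get
\[
\|\Gamma^A(f^{[n]})(K,\dots,K)\|_1\leq c_\varepsilon(f)\|K\|_n^n
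\]
for all Hermitian $K$. By polarization, the symmetrization of $\Gamma^A(f^{[n]})$ has norm at most $Cc_\varepsilon(f)$ on arbitrary matrices. Apply this to $A\otimes I_{n+1}$ and the matrices $X_l\otimes e_{l-1,l}$, where $(e_{i,j})_{i,j=0}^n$ are the matrix units. Only one ordering contributes, and therefore $\mu\leq Cc_\varepsilon(f)$. This proves \eqref{equiv}.

\emph{Step 4: infinite dimension.} By \eqref{limits} and the lower semicontinuity of the trace norm, the best constant in (ii) equals $c_\infty(f)$. Hence (ii), (iii) and (iv) are equivalent, and they imply (i).

Suppose that they fail. By \eqref{equiv}, $c_\varepsilon(f)=\infty$ for every $\varepsilon$. So there are Hermitian matrices $B_j$ and $M_j$ with
\[
\|M_j\|_n^n\leq2^{-j},\qquad\|R_n(f;B_j,M_j)\|_1>2^j\|M_j\|_n^n.
\]
Replacing each pair by a direct sum of copies of itself, we may also assume that $\|M_j\|_n^n>2^{-j-1}$. Then $K=\bigoplus_jM_j$ belongs to $\Sc^n$, while for $A=\bigoplus_jB_j$ the remainder is not of trace class. So (i) fails. The assertion about \eqref{TF} follows from Theorem \ref{ThmA}.
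\end{proof}

We conclude by locating $\Kc_n$ among familiar classes. Both propositions below use the following observation, which holds because a variance dominates the mean of the variances on the parts of a partition:
\begin{equation}\label{alternate}
\text{if }|c_{2i}-c_{2i-1}|\geq2\delta\text{ for all }i,\text{ then }\osc(c_1,\dots,c_{2^L})\geq L\delta .
\end{equation}

\begin{proposition}
Every $f\in\Kc_n$ is $n$ times differentiable at every point. If $f^{(n-1)}$ is operator Lipschitz, then $f\in\Kc_n$. In particular, $\Kc_n$ is not contained in $C^n(\R)$.
\end{proposition}

\begin{proof}
Let $f\in\Kc_n$ and $t\in\R$. If the bounded function $T_tf$ had two cluster values at $0$, increasing sequences alternating between them would contradict \eqref{alternate}. So $T_tf(h)$ has a limit $\gamma$ as $h\to0$. The functions $g_\lambda(x)=x^nT_tf(\lambda x)$ have uniformly bounded $n$th derivatives, vanish to order $n$ at $0$, and converge pointwise to $\gamma x^n$ as $\lambda\to0$. By the Arzel\`a--Ascoli theorem,
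\[
\frac{f^{(n-1)}(t+\lambda)-f^{(n-1)}(t)}{\lambda}=g_\lambda^{(n-1)}(1)\longrightarrow n!\,\gamma .
\]

If $g=f^{(n-1)}$ is operator Lipschitz, then $g$ is differentiable and $g^{[1]}$ is a Schur multiplier \cite{AP16}. Condition (iii) follows from the identity
\[
\phi_t(s,u)=\int_0^1\frac{\theta(1-\theta)^{n-2}}{(n-2)!}\,g^{[1]}\big(t+\theta(s-t),\,t+\theta(u-t)\big)\,d\theta .
\]
Finally, $x^2\sin(1/x)$ is operator Lipschitz \cite{AP16}, and its derivative is discontinuous.
\end{proof}

Let $\omega$ be a nonzero modulus of continuity, that is, a continuous, nondecreasing and subadditive function on $[0,\infty)$ with $\omega(0)=0$. Let $C^{n,\omega}$ be the space of $f\in C^n(\R)$ such that $f^{(n-1)}$ and $f^{(n)}$ are bounded and $|f^{(n)}(x)-f^{(n)}(y)|=O(\omega(|x-y|))$.

\begin{proposition}\label{modulus}
The inclusion $C^{n,\omega}\subset\Kc_n$ holds if and only if
\[
\omega(r)=O\big(1/\log\log(1/r)\big)\qquad\text{as }r\to0 .
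\]
\end{proposition}

\begin{proof}
Assume the condition on $\omega$ and let $f\in C^{n,\omega}$. In this proof, constants may depend on $f$ and $\omega$ but not on $t$. By Lemma \ref{maxSchur}, we must bound $\|T_tf(s\vee u)\|_\sm$. Write
\[
T_tf=\gamma\chi_{\{|h|<1\}}+m_1+m_2,\qquad\gamma=f^{(n)}(t)/n!,
\]
where $m_1$ is supported in $\{|h|\geq1\}$ and $m_2$ in $\{|h|<1\}$. The first term gives the rank one multiplier $\gamma\chi_{\{|s|<1\}}\chi_{\{|u|<1\}}$. Lemma \ref{annuli} controls the blocks $\ell(s)=\ell(u)$. By symmetry, it remains to bound $m_i(s)\chi_{\{\ell(s)>\ell(u)\}}$ for $i=1,2$.

Since $f^{(n-1)}$ is bounded, $|m_1(h)|\leq C/|h|$. Splitting according to the value of $\ell(s)$ gives rank one multipliers with summable norms.

By \eqref{HG}, $|m_2(h)|\leq C\omega(|h|)$. Hence $|m_2|\leq C2^{-k}$ on
\[
B_k=\big\{h: 2^{2^k}\leq1-\ell(h)<2^{2^{k+1}}\big\},\qquad k\geq0 .
\]
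Repeated bisection shows that triangular truncation on $M$ points has norm at most $1+\log_2M$. So $\chi_{\{\ell(s)>\ell(u)\}}$ has norm at most $C2^k$ on $B_k\times B_k$, and these diagonal blocks contribute at most $C$. What is left is $\sum_km_2(s)\chi_{B_k}(s)\chi_{\bigcup_{l>k}B_l}(u)$, whose norm is at most $C\sum_k2^{-k}$. Thus $f\in\Kc_n$.

Conversely, choose a compactly supported $f\in C^{n,\omega}$ with $f^{(n)}(x)=\operatorname{sgn}(x)\,\omega(|x|)$ on $[-1,1]$. For $0<|h|\leq1$,
\[
\operatorname{sgn}(h)\,T_0f(h)=\int_0^1\frac{(1-\theta)^{n-1}}{(n-1)!}\,\omega(\theta|h|)\,d\theta\geq\frac{\omega(|h|)}{2^{n+1}n!},
\]
because $\omega(\theta r)\geq\omega(r)/2$ for $\theta\geq1/2$. Apply \eqref{alternate} to the values of $T_0f$ at $h_i=(-1)^i2^{i-2^L}$, $1\leq i\leq2^L$. We obtain
\[
[f]_n\geq\frac{L\,\omega(2^{-2^L})}{2^{n+1}n!}.
\]
If $f\in\Kc_n$, the right-hand side is bounded in $L$. Since $\omega$ is nondecreasing, this is the stated condition.
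\end{proof}

\begin{thebibliography}{99}

\bibitem{AJPR} A.~B. Aleksandrov, S. Janson, V.~V. Peller and R. Rochberg, \emph{An interesting class of operators with unusual Schatten--von Neumann behavior}, arXiv:math/0103028.

\bibitem{AP11} A.~B. Aleksandrov and V.~V. Peller, \emph{Trace formulae for perturbations of class $S_m$}, J. Spectr. Theory 1 (2011), 1--26.

\bibitem{AP16} A.~B. Aleksandrov and V.~V. Peller, \emph{Operator Lipschitz functions}, Russian Math. Surveys 71 (2016), 605--702.

\bibitem{Al} B. Alpert, \emph{A class of bases in $L^2$ for the sparse representation of integral operators}, SIAM J. Math. Anal. 24 (1993), 246--262.

\bibitem{CR} M. Caspers and J. Reimann, \emph{On the best constants of Schur multipliers of second order divided difference functions}, Math. Ann. (2025).

\bibitem{CCGP1} A. Chattopadhyay, C. Coine, S. Giri and C. Pradhan, \emph{Trace formulas for $\Sc^p$-perturbations and extension of Koplienko--Neidhardt trace formulas}, arXiv:2411.16426.

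\bibitem{CCGP2} A. Chattopadhyay, C. Coine, S. Giri and C. Pradhan, \emph{Noncommutative $L_p$-differentiability and trace formulae}, arXiv:2602.10694.

\bibitem{Co} C. Coine, \emph{Perturbation theory and higher order $\Sc^p$-differentiability of operator functions}, Rev. Mat. Iberoam. 38 (2022), 189--221.

\bibitem{CLPST} C. Coine, C. Le Merdy, D. Potapov, F. Sukochev and A. Tomskova, \emph{Resolution of Peller's problem concerning Koplienko--Neidhardt trace formulae}, Proc. Lond. Math. Soc. 113 (2016), 113--139.

\bibitem{CLSS} C. Coine, C. Le Merdy, A. Skripka and F. Sukochev, \emph{Higher order $\Sc^2$-differentiability and application to Koplienko trace formula}, J. Funct. Anal. 276 (2019), 3170--3204.

\bibitem{Cu} I. Cuculescu, \emph{Martingales on von Neumann algebras}, J. Multivariate Anal. 1 (1971), 17--27.

\bibitem{DLMV} F. Di Plinio, K. Li, H. Martikainen and E. Vuorinen, \emph{Multilinear singular integrals on non-commutative $L^p$ spaces}, Math. Ann. 378 (2020), 1371--1414.

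\bibitem{Di} S. Dirksen, \emph{Weak-type interpolation for noncommutative maximal operators}, J. Operator Theory 73 (2015), 515--532.

\bibitem{HLRW} G. Hong, W. Li, \'E. Ricard and L. Wang, \emph{Noncommutative maximal inequalities for polynomial ergodic averages}, arXiv:2610.06455.

\bibitem{Ju} M. Junge, \emph{Doob's inequality for non-commutative martingales}, J. Reine Angew. Math. 549 (2002), 149--190.

\bibitem{Ko} L.~S. Koplienko, \emph{The trace formula for perturbations of nonnuclear type}, Sibirsk. Mat. Zh. 25 (1984), 62--71.

\bibitem{LS} C. Le Merdy and A. Skripka, \emph{Higher order differentiability of operator functions in Schatten norms}, J. Inst. Math. Jussieu 19 (2020), 1993--2016.

\bibitem{Pe05} V.~V. Peller, \emph{An extension of the Koplienko--Neidhardt trace formulae}, J. Funct. Anal. 221 (2005), 456--481.

\bibitem{Pe06} V.~V. Peller, \emph{Multiple operator integrals and higher operator derivatives}, J. Funct. Anal. 233 (2006), 515--544.

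\bibitem{Pe16} V.~V. Peller, \emph{The Lifshitz--Krein trace formula and operator Lipschitz functions}, Proc. Amer. Math. Soc. 144 (2016), 5207--5215.

\bibitem{PSS} D. Potapov, A. Skripka and F. Sukochev, \emph{Spectral shift function of higher order}, Invent. Math. 193 (2013), 501--538.

\bibitem{PSST} D. Potapov, A. Skripka, F. Sukochev and A. Tomskova, \emph{Multilinear Schur multipliers and Schatten properties of operator Taylor remainders}, Adv. Math. 320 (2017), 1063--1098.

\bibitem{ST} A. Skripka and A. Tomskova, \emph{Multilinear operator integrals: theory and applications}, Lecture Notes in Math. 2250, Springer, 2019.

\end{thebibliography}

\end{document}
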